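\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{teoA}{Theorem A}
\newtheorem*{teoB}{Theorem B}
\newtheorem*{teoC}{Theorem C}
\newtheorem*{corD}{Corollary D}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\dist}{dist}

\title[The Bernoulli property with one dimensional center]{The Bernoulli property for partially hyperbolic diffeomorphisms with one dimensional center}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every accessible conservative $C^2$ partially hyperbolic diffeomorphism with one dimensional center is Bernoulli. As a result, a conservative $C^2$ partially hyperbolic diffeomorphism of a closed 3-manifold is Bernoulli unless some torus is tangent to $E^s\oplus E^u$. This answers, in class $C^2$, a question of Fenley and Potrie about hyperbolic 3-manifolds. Class $C^{1+}$ suffices unless the center derivatives of all iterates are uniformly bounded.
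\end{abstract}

\maketitle

\section{Introduction}

A conservative system is as random as possible, in the measurable sense, when it is isomorphic to a Bernoulli shift. Ornstein and Weiss \cite{OW} proved this for geodesic flows in negative curvature, and Pesin \cite{Pe} proved it for every smooth $K$-system without zero Lyapunov exponents. For partially hyperbolic diffeomorphisms with one dimensional center, accessibility implies the $K$-property \cite{BW,HHU1,Br}. When some exponent vanishes, however, the $K$-property does not imply the Bernoulli property, and there are smooth counterexamples already in dimension four \cite{KRV}.

Fenley and Potrie \cite[Theorem A]{FP1} showed that all conservative $C^{1+}$ partially hyperbolic diffeomorphisms of closed hyperbolic 3-manifolds are $K$-systems. They later extended this to every 3-manifold whose fundamental group is not virtually solvable \cite{FP2,FP3}, which completed the proof of the Hertz--Hertz--Ures ergodicity conjecture. (See \cite{FU} for accessibility without recurrence assumptions.) In \cite[\S 2.2]{FP1} they asked whether these systems are Bernoulli. We prove the Hertz--Hertz--Ures conjecture with the Bernoulli property in place of ergodicity.

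\begin{teoA}
Let $f$ be a conservative $C^2$ partially hyperbolic diffeomorphism of a closed 3-manifold $M$. If no torus is tangent to $E^s\oplus E^u$, then $f$ is Bernoulli with respect to volume. In particular $f$ is Bernoulli whenever $M$ is hyperbolic or, more generally, $\pi_1(M)$ is not virtually solvable.
\end{teoA}

Given what is known about accessibility in dimension three, this follows from a result that holds in every dimension.

\begin{teoB}
Let $f$ be a conservative $C^2$ partially hyperbolic diffeomorphism of a closed manifold, with $\dim E^c=1$. If $f$ is accessible, then $f$ is Bernoulli with respect to volume.
\end{teoB}

There is no assumption on the center exponent, on dynamical coherence, or on absolute continuity of center foliations. Whether accessibility implies the Bernoulli property was asked by Burns, and by Wilkinson for Lyapunov stable center; see \cite[\S 1.1]{Po}, and also \cite{DKR}. Theorem B answers these questions for $C^2$ maps with one dimensional center.

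The center of $f$ is \emph{neutral} if $\|Df^n|_{E^c(x)}\|$ is bounded uniformly in $x\in M$ and $n\in\ZZ$. Only this case requires two derivatives.

\begin{teoC}
Theorems A and B hold for diffeomorphisms of class $C^{1+}$ whose center is not neutral.
\end{teoC}

For instance, one hyperbolic periodic point is enough to exclude a neutral center. Accessibility holds on a $C^1$-open and $C^r$-dense set of conservative diffeomorphisms with one dimensional center \cite{HHU1}, so we also get:

\begin{corD}
For $2\le r\le\infty$, the Bernoulli property holds on a $C^1$-open and $C^r$-dense subset of the conservative $C^r$ partially hyperbolic diffeomorphisms with one dimensional center.
\end{corD}

By \cite{Pe}, what is new in these statements is the case of zero center exponent. The closest earlier results in that case need an additional hypothesis. Ponce, Tahzibi and Var\~ao \cite{PTV} treat derived from Anosov maps of $\mathbb T^3$, and Ponce \cite{Po} treats Lyapunov stable center, in both cases assuming absolute continuity of a center stable or center unstable foliation. Avila, Viana and Wilkinson \cite{AVW} show that perturbations of time one maps of geodesic flows on negatively curved surfaces embed in flows when the center is absolutely continuous. Dolgopyat, Kanigowski and Rodriguez Hertz \cite{DKR} deduce the Bernoulli property from exponential mixing.

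Two cases are not decided here. The first is a neutral center in regularity below $C^2$. By \cite{BZ}, on a hyperbolic 3-manifold such a map is, up to finite lifts and iterates, conjugate to the time one map of a topological Anosov flow. The second is that of $K$-systems which are neither accessible nor Anosov.

\section{Setting and strategy}

\subsection{Definitions}
Manifolds are closed and connected, and carry a Riemannian metric of diameter at most $1$. A diffeomorphism $f$ is \emph{partially hyperbolic} if there is a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into nonzero bundles such that, for some $N$ and all unit vectors $v^s,v^c,v^u$ in these bundles at the same point,
\[
\|Df^Nv^s\|<\min\{1,\|Df^Nv^c\|\},\qquad \max\{1,\|Df^Nv^c\|\}<\|Df^Nv^u\|.
\]
The foliations tangent to $E^s$ and $E^u$ are $\cW^s$ and $\cW^u$, and $\cW^u_r(x)$ is the ball of radius $r$ in the leaf of $x$. The map is \emph{accessible} if any two points are joined by a path made of finitely many arcs in stable or unstable leaves. It is \emph{conservative} if it preserves a smooth volume $\mu$, normalized to have mass one. Class $C^{1+}$ means that $Df$ is H\"older.

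We always assume $\dim E^c=1$, and we write $d=d_s+1+d_u$ for the dimensions. Put
\[
S_n(x)=\log\|Df^n|_{E^c(x)}\|\quad(n\in\ZZ),\qquad \varphi=S_1 .
\]
Let $J^s_n$ and $J^u_n$ be the Jacobians of $f^n$ along $E^s$ and $E^u$.

\subsection{Results that we use}\label{ss.used}
\begin{itemize}
\item[(R1)] Very weak Bernoulli processes are Bernoulli. Factors, roots, inverses and increasing limits of Bernoulli systems are Bernoulli, where infinite entropy is allowed \cite{Or}.
\item[(R2)] If $f$ is $C^{1+}$, conservative and accessible, then it is a $K$-system \cite{BW,HHU1,Br}. If moreover $\int\varphi\,d\mu\le0$, then $\cW^u$ is the Pesin unstable foliation. Its saturated sets form the Pinsker algebra (\cite{Pe}, \cite[Theorem B]{LY}, \cite{Br}). Hence every measurable union of unstable leaves has measure $0$ or $1$.
\item[(R3)] If $f$ is accessible, the connecting paths can be chosen with a bounded number of arcs of bounded length. If $f$ is also $C^2$ and conservative, every measurable solution $v$ of $\varphi=v\circ f-v$ agrees almost everywhere with a H\"older solution \cite[\S 4 and Theorem A]{Wi}.
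\item[(R4)] If the center is neutral, there are invariant foliations tangent to $E^s\oplus E^c$, $E^c\oplus E^u$ and $E^c$ \cite[Corollary 7.6]{HHU2}.
\item[(R5)] A conservative $C^{1+}$ partially hyperbolic diffeomorphism of a 3-manifold is accessible, or Anosov, or has a torus tangent to $E^s\oplus E^u$. It is accessible if $\pi_1(M)$ is not virtually solvable. This rests on \cite{FP2,FP3,Ha,HS}; see \cite[Theorem 3.1]{Fe}.
\end{itemize}
We also use Hopf's ratio ergodic theorem, and Maharam's theorem that the Maharam extension of a nonsingular automorphism without wandering sets has no wandering sets \cite{Aa}.

\subsection{Strategy of the proof}
We must couple the futures of two unstable disks so that the orbits are close most of the time. When the center exponent vanishes, a pair that is close may separate again. Bringing it back together takes a bounded time on average, so it is enough that the \emph{expected} time spent together be infinite. The model is a centered random walk, which needs infinite expected time to exceed a given level. The precise condition is
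\begin{equation}\label{e.div}
\sum_{n\ge0}\mu\{Z_n\le K\}=\infty\ \text{ for some }K,\qquad\text{where } Z_n=\sum_{k=0}^ne^{\theta S_k}
\end{equation}
and $\theta$ is a H\"older exponent fixed below.

If \eqref{e.div} fails, we build a measure with Jacobian $e^{\theta\varphi/2}$, in the manner of Patterson's conformal measures. It is regular along stable leaves by construction. Recurrence then forces it to be regular along unstable leaves. This is an infinite measure analogue of the invariance principle \cite{AV,CP}, and we prove it by a large deviation argument in the spirit of \cite{CYZ}. A variant of the julienne argument of \cite{BW} then shows that the measure has bounded density, and so the center is neutral.

For a neutral center, points at center distance $t$ can be coupled for a time of almost $t^{-2}$. We move along the center using $su$-quadrilaterals, as one does for compact group extensions \cite{Do}. The cost of doing this with enough precision is controlled by a length--area sweepout of a disk, a discrete relative of \cite{BS}.

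\section{Preliminaries and reductions}

From now on $f$ is $C^{1+}$, conservative and accessible. The letters $C$ and $c$ denote positive constants that may change from line to line.

\subsection{Conventions}\label{ss.conv}
By (R1) we may replace $f$ by a nonzero power. This does not affect accessibility or neutrality. We therefore assume that $\int\varphi\,d\mu\le0$, and that for some $\eps_0>0$ all unit vectors $v^s\in E^s$, $v^u\in E^u$ based within $\eps_0$ of $x$ satisfy
\begin{equation}\label{e.dom}
\|Dfv^s\|\le\tfrac1{100}\min\{1,e^{\varphi(x)}\},\qquad \|Dfv^u\|\ge100\max\{1,e^{\varphi(x)}\}.
\end{equation}
Since $f$ is conservative,
\begin{equation}\label{e.vol}
C^{-1}\le J^s_n\,e^{S_n}J^u_n\le C.
\end{equation}

A \emph{plaque} is a local leaf of size at most $\eps_0$, and the plaque of $x$ is $\cW^u_{\eps_0}(x)$. We take $\eps_0$ so small that plaques are nearly flat in exponential charts. If two points lie in a plaque and their first $n$ iterates stay much closer than $\eps_0$, then by induction each of these pairs of iterates lies in a plaque. Leaf volume is written $dw$ or $|\cdot|$.

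The conditional measures of $\mu$ on unstable plaques are proportional to $\rho(z,w)\,dw$, where
\[
\rho(z,w)=\prod_{j\ge1}\frac{J^u_1(f^{-j}z)}{J^u_1(f^{-j}w)} .
\]
Fix $\theta\in(0,1)$ such that $Df$, the three bundles, the local stable and unstable holonomies \cite{PSW} and $\rho$ are $\theta$-H\"older. Any smaller $\theta$ works as well.

A finite measure $\nu$ is \emph{$u$-regular} if, for some $A$, its conditional measures in small unstable foliation boxes have densities that vary by a factor at most $A$ on each plaque. We define \emph{$s$-regular} in the same way. The volume is both. For a regular measure and Borel functions $g_1,g_2\ge0$ supported in a box,
\begin{equation}\label{e.reg}
\int_\gamma g_1\le\int_\gamma g_2\ \text{ for every plaque $\gamma$ of the box}\quad\Longrightarrow\quad\nu(g_1)\le A\,\nu(g_2).
\end{equation}
Conversely, \eqref{e.reg} for compactly supported Lipschitz functions implies regularity. Indeed, it extends to continuous functions by approximation. If $I_i$ is the plaque integral of $g_i$, we apply it to $hI_2g_1$ and $hI_1g_2$ for all continuous functions $h\ge0$ of the plaque, and let $g_1,g_2$ run over a countable dense set. In particular, regularity with a given $A$ passes to weak limits.

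\subsection{Tubes}
Define
\[
T(x,n,r)=\{z:\ \dist(f^kz,f^kx)\le re^{S_k(x)}\text{ for }0\le k\le n\}.
\]
This tube is \emph{admissible} if $r^\theta Z_n(x)\le c_0$, for a small constant $c_0$.

\begin{lemma}\label{l.tube}
There are $c_0$ and $C_1$ with the following property. Let $T=T(x,n,r)$ be admissible, and put $r_k=re^{S_k(x)}$ and $V=r_n^{d_u}/J^u_n(x)$.
\begin{itemize}
\item[(a)] On $T$, for $k\le n$, the functions $S_k$ and $\log J^u_k$ differ from their values at $x$ by at most $Cr^\theta Z_n(x)\le1/4$.
\item[(b)] Every unstable plaque meets $T$ in volume at most $CV$. Every stable plaque meets $f^nT$ in volume at most $Cr^{d_s}J^s_n(x)$.
\item[(c)] The unstable plaque of any point of $B(x,r/C_1)$ meets $T$ in volume at least $cV$. Hence $\mu(T)\ge cr^{d-d_u}V$.
\item[(d)] If $T$ meets an admissible tube $T(x',n',r)$ with $n'\ge n$, then $x'\in T(x,n,3r)$.
\end{itemize}
The same statements hold for $f^{-1}$.
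\end{lemma}

\begin{proof}
Item (a) is H\"older continuity, and (d) follows from (a) because $1+e^{1/2}<3$. The part of $T$ in an unstable plaque is sent by $f^n$ into an unstable ball of radius $Cr_n$. This gives the first half of (b). The second half is the first one for $f^{-1}$, since $f^nT$ is the tube for $f^{-1}$ with data $(f^nx,n,r_n)$.

For (c), use exponential charts at the points $f^kx$, with the norm $\max\{\|v^s\|,\|v^c\|,\|v^u\|\}$. Let $p_0$ be the point where the given plaque crosses $E^s\oplus E^c$. Let $p_{k+1}$ be the point where the plaque of $fp_k$ crosses $E^s\oplus E^c$ in the next chart, and let $\delta_k$ be the norm of $p_k$. The nonlinear part of $f$ at $p_k$ is $O(\delta_k^{1+\theta})$. So $p_{k+1}$ is within $C\delta_k^{1+\theta}$ of $fp_k$, and
\[
\delta_{k+1}\le e^{\varphi(f^kx)}\delta_k(1+C\delta_k^\theta).
\]
By induction and admissibility, $\delta_k\le2\delta_0e^{S_k(x)}$. Let $y=f^{-n}p_n$. By \eqref{e.dom}, the leaf distance from $f^ky$ to $p_k$ is at most $C\delta_0e^{S_k(x)}\sum_{j>k}100^{k-j}$. For large $C_1$, the point $y$ therefore lies in the given plaque and in $T(x,n,r/2)$. By \eqref{e.dom} again, $f^{-n}\cW^u_{r_n/2}(f^ny)\subset T$, and this set has volume at least $cV$. The bound on $\mu(T)$ follows by comparing $T$ with $B(x,r/C_1)$ in \eqref{e.reg}.
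\end{proof}

\subsection{A Markov chain}\label{ss.chain}
To avoid the boundaries of unstable partitions, we realize $f$ as a factor of a Markov chain. Fix $\eps\ll\eps_0$. For points in a common unstable plaque put $\chi(z,w)=\max\{\eps-\dist(z,w),0\}^2$. Integrating along plaques, define
\begin{gather*}
A_1(z)=\int\chi(z,p)\,dp,\qquad A_2(p)=\int\frac{\chi(w,p)\rho(p,w)}{A_1(w)}\,dw,\\
q(z,w)=\int\frac{\chi(z,p)\chi(w,p)\rho(p,w)}{A_1(z)A_1(w)A_2(p)}\,dp .
\end{gather*}
Then $q(z,\cdot)$ is a bounded probability density. It vanishes outside $\cW^u_{3\eps}(z)$ and is at least $c$ on $\cW^u_\eps(z)$. Also $q(z,w)=\rho(z,w)q(w,z)$. So the kernel $q$ is reversible for the measure $\rho(z,w)\,dw$ on each leaf, and hence for $\mu$.

Let $(z_k)$ be the Markov chain in which $z_{k+1}$ has density $q(fz_k,\cdot)$. We write $\PP_z$ for its law when $z_0=z$, and $\PP_\mu$ for the stationary law with marginal $\mu$. Put $x_k=f^{-k}z_k$. By \eqref{e.dom},
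\begin{equation}\label{e.shadow}
f^jx_k\in\cW^u_{\eps/10}(z_j)\qquad(0\le j\le k).
\end{equation}
The sequence $x_k$ converges, and under $\PP_\mu$ each $x_k$ has law $\mu$. The map $(z_k)\mapsto\lim x_k$ therefore exhibits $(f,\mu)$ as a factor of the stationary chain.

Define the pseudometrics
\[
W_{m,n}(z,z')=\inf\ \EE\,\frac1n\sum_{k=m}^{m+n-1}\dist(z_k,z'_k),\qquad W_n=W_{0,n},
\]
where the infimum is over all couplings of $\PP_z$ and $\PP_{z'}$.

\begin{lemma}\label{l.vwb}
If $\iint W_n\,d\mu\,d\mu\to0$, then $f$ is Bernoulli.
\end{lemma}

\begin{proof}
Let $\xi$ be a finite partition of $M$ whose boundary has measure zero. Start the two chains at independent points with law $\mu$. For any coupling and any $\eta>0$,
\[
\PP\{\xi(z_k)\ne\xi(z'_k)\}\le\mu\{\dist(\cdot,\partial\xi)\le\eta\}+\eta^{-1}\EE\dist(z_k,z_k').
\]
So the mean $\bar d$-distance between the law of $(\xi(z_k))_{1\le k<n}$ given $z_0$ and its unconditional law tends to zero. By the Markov property and convexity of $\bar d$, the same bound holds given any finite part of the past of $(\xi(z_k))$. This process is therefore very weak Bernoulli. Take an increasing sequence of such partitions with diameters tending to zero, and apply (R1).
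\end{proof}

\subsection{Coupling nearby points}
Two nearby unstable plaques are graphs over the same plane in a chart. By the \emph{projection} from one to the other we mean the map that preserves the coordinate in this plane.

\begin{lemma}\label{l.kernel}
Let $\pi$ be the projection from $\cW^u_{10\eps}(z)$ to the plaque of $z'$. Suppose that $\dist(z,z')$, $\dist(w,\pi w)$, $|\log\operatorname{Jac}\pi|$ and $|\log\rho(\pi p,\pi w)-\log\rho(p,w)|$ are all at most a small number $\eta$. Then $q'(w)=q(z',\pi w)\operatorname{Jac}\pi(w)$ is a probability density, and
\[
\big|\sqrt{q'(w)}-\sqrt{q(z,w)}\big|\le C\eta .
\]
\end{lemma}

\begin{proof}
The image of $\pi$ contains $\cW^u_{8\eps}(z')$, so we can change variables by $\pi$ in all the integrals that define $q(z',\cdot)$. This changes $\sqrt\chi$, $A_1$, $A_2$ and $\rho$ by $O(\eta)$, and the last three are bounded below. Now $\sqrt{q(z,w)}$ is the $L^2(dp)$ norm of $\sqrt{\chi(z,p)}\sqrt{\chi(w,p)}$ times a positive factor built from $A_1,A_2,\rho$. So it changes by $O(\eta)$.
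\end{proof}

For a path of the chain put
\[
s_k=S_k(x_k),\qquad Y_n=1+\sum_{k<n}\frac{e^{\theta s_k}}{q(fz_k,z_{k+1})}.
\]
If $f^kx$ lies in the plaque of $z_k$, then \eqref{e.shadow} and the boundedness of $q$ give
\begin{equation}\label{e.ZY}
|S_j(x)-s_j|\le C\quad(j\le k),\qquad Z_{k+1}(x)\le CY_k .
\end{equation}
A coupling of two chains is \emph{Markovian} if each coordinate has the correct transition law given the joint past.

\begin{lemma}\label{l.lock}
There is $C_2$ with the following property. If $\dist(z,z')^\theta\le\delta$, there are a Markovian coupling of $\PP_z$ and $\PP_{z'}$ and a stopping time $\tau\ge1$ such that:
\begin{itemize}
\item[(a)] $\dist(z_k,z'_k)\le C\delta e^{s_k}$ for $k<\tau$;
\item[(b)] $\PP(\tau>n\mid z_0,\dots,z_n)\ge1-C_2\delta^\theta Y_n$;
\item[(c)] if $\tau>n$ and $C_2\delta^\theta Y_n\le1/2$, then the second path satisfies $Y'_n\le C_2Y_n$.
\end{itemize}
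\end{lemma}

\begin{proof}
Suppose that $\tau>k$. If $C_2\delta^\theta Y_k>1$, set $\tau=k+1$ and continue independently. In this case (b) is trivial for $n\ge k$.

Otherwise let $w\in\cW^u_{10\eps}(fz_k)$ and $x=f^{-k-1}w$. By H\"older continuity of the holonomy, $x$ is within $C\delta$ of the plaque of $z'$. By \eqref{e.ZY}, the tube $T(x,k+1,CC_1\delta)$ is admissible and has radii much smaller than $\eps$, provided $C_2$ is large. Lemma \ref{l.tube}(c) gives a point $y$ of this tube in the plaque of $z'$. For $j\le k$ the points $f^jy$ and $z'_j$ stay $2\eps$-close, so they lie in a common plaque. Thus $w$ is within $C\delta e^{s_k}$ of the plaque of $fz'_k$, with $C$ independent of $k$.

Since $E^u$ and $\rho$ are H\"older, Lemma \ref{l.kernel} applies to $fz_k$ and $fz'_k$ with $\eta=C\delta^\theta e^{\theta s_k}$. Write $q=q(fz_k,\cdot)$ and choose $z_{k+1}$ with density $q$. With probability $\min\{1,q'/q\}$, evaluated at $z_{k+1}$, put $z'_{k+1}=\pi z_{k+1}$. Otherwise set $\tau=k+1$ and choose $z'_{k+1}$ from the remaining part of its law. From time $\tau$ on, run the chains independently.

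Item (a) is clear. Given the first path, the probability of failure at this step is at most $C\delta^\theta e^{\theta s_k}/q(fz_k,z_{k+1})$. Summing over $k$ gives (b). Under the hypothesis of (c), we have $q'\ge q/2$ at each step. Also $|s'_k-s_k|\le C$, by Lemma \ref{l.tube}(a) and \eqref{e.ZY} applied to the point $y$ above. This gives (c).
\end{proof}

\section{Proof of Theorems A, B and C}

With the conventions of \S\ref{ss.conv}, we distinguish two cases.

\medskip\noindent
{\bf Case I} -- The center is not neutral.

Here $f$ is Bernoulli by the next two propositions. They are proved in sections \ref{s.div} and \ref{s.renew}, and only need class $C^{1+}$.

\begin{proposition}\label{p.div}
If \eqref{e.div} fails, then the center is neutral.
\end{proposition}

\begin{proposition}\label{p.renew}
If \eqref{e.div} holds, then $f$ is Bernoulli.
\end{proposition}

\noindent
{\bf Case II} -- The center is neutral.

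This case is treated in section \ref{s.neutral}.

\begin{proposition}\label{p.neutral}
If $f$ is $C^2$ and its center is neutral, then $f$ is Bernoulli.
\end{proposition}

These propositions prove Theorem B and its version in Theorem C. Conservative $C^{1+}$ Anosov diffeomorphisms are Bernoulli, so (R5) gives Theorem A and the rest of Theorem C.

\section{Case I -- Divergence of the series}\label{s.div}

In this section we prove Proposition \ref{p.div}. We assume that $\sum_n\mu\{Z_n\le K\}<\infty$ for every $K$. Put $\beta=\theta/2$ and $Z_n^-=\sum_{k=0}^ne^{\theta S_{-k}}$.

\subsection{A conformal measure}
Since $\int\varphi\,d\mu\le0$, we have $\limsup_n S_{-n}\ge0$ almost everywhere. This follows from Birkhoff's theorem when the integral is negative, and from Atkinson's recurrence theorem \cite{At} when it is zero. Hence
\begin{equation}\label{e.rec}
Z_n^-\to\infty\quad\text{$\mu$-almost everywhere.}
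\end{equation}

\begin{lemma}\label{l.sigma}
There is an $s$-regular probability $\sigma$ such that $\sigma(fB)=\int_Be^{\beta\varphi}\,d\sigma$ for all Borel sets $B$. It has no wandering sets of positive measure.
\end{lemma}

\begin{proof}
We have $1/Z_n(f^{-n}x)=e^{\theta S_{-n}(x)}/Z^-_n(x)$. If a positive series $\sum a_n$ diverges, then so does $\sum a_n/(a_0+\dots+a_n)$. So \eqref{e.rec} and the invariance of $\mu$ give $\sum_n\int Z_n^{-1}\,d\mu=\infty$. Since $Z_n\ge1$, the functions
\[
H_N=\sum_{n=0}^NZ_n^{-1/2}
\]
satisfy $\mu(H_N)\to\infty$. Let $\sigma$ be a weak accumulation point of $H_N\mu/\mu(H_N)$. Each $Z_n$ varies by a uniformly bounded factor on stable plaques, so $\sigma$ is $s$-regular.

From $Z_{n+1}-1=e^{\theta\varphi}Z_n\circ f$ we get
\[
|H_N\circ f-e^{\beta\varphi}H_N|\le C+C\sum_{n\le N}Z_n^{-3/2}.
\]
For every $K$, the last sum has integral at most $\sum_n\mu\{Z_n\le K\}+\mu(H_N)/K$. By our assumption its integral is therefore $o(\mu(H_N))$. This gives the formula for $\sigma(fB)$.

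Next we show that $Z^-_\infty=\infty$ almost everywhere for $\sigma$. Let $E=\{Z_\infty^-\le K\}$ and fix $r$ with $(3r)^\theta K\le c_0$. Given $n$, take a maximal disjoint family of tubes for $f^{-1}$ of length $n$ and radius $r$, centered in $E$. By Lemma \ref{l.tube}(d), the tubes of radius $3r$ cover $E$. By $s$-regularity and Lemma \ref{l.tube}(b),(c), the $\sigma$-measure of each larger tube is at most $C(r)$ times the $\mu$-measure of the smaller one. Thus $\sigma(E)\le C(r)\,\mu\{Z^-_n\le2K\}$, which tends to zero by \eqref{e.rec}.

It follows that $\sum_ne^{\beta S_{-n}}=\infty$ almost everywhere for $\sigma$. The integral of this sum over a wandering set $B$ is $\sum_n\sigma(f^{-n}B)\le1$. Hence $\sigma(B)=0$.
\end{proof}

\subsection{Regularity along unstable leaves}

\begin{lemma}\label{l.ureg}
The measure $\sigma$ is $u$-regular.
\end{lemma}

\begin{proof}
Let $g_1,g_2\ge0$ be Lipschitz functions that satisfy the hypothesis of \eqref{e.reg} in an unstable box. Let $g=g_1-Ag_2$, where the constant $A$ is chosen in Step 1 and depends only on $f$. We suppose that $\sigma(g)>0$ and derive a contradiction.

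Let $\omega(y)=\min\{1,e^{\theta y}\}$. For parameters $y\in\RR$ and $L\ge1$, define functions on $M$ by
\[
y_k=y+S_k,\qquad N_k=\sum_{j<k}\omega(y_j),\qquad w_k=\omega(y_k)e^{-N_k/L},\qquad G_n=\sum_{k<n}w_k\,g\circ f^k .
\]
Comparison with an integral gives
\begin{equation}\label{e.tail}
\sum_{k\ge n}w_k\le CLe^{-N_n/L},
\end{equation}
so $G_\infty$ is well defined.

\smallskip\noindent
\emph{Step 1: $G_\infty$ is rarely large for $\mu$.}
Suppose that $f^nx$ and $f^nx'$ lie in one unstable plaque. For $k\le n$, the values of $S_k$, of $N_k$ and of $\log w_k$ at $x$ and $x'$ differ by at most $C\,100^{-\theta(n-k)}$. So the values of $G_n$ differ by at most a constant depending on $g$. If $t>0$ is small in terms of $g$, the function $(e^{tG_n}w_n)\circ f^{-n}$ times the conditional density of $\mu$ therefore varies on each plaque by a factor at most $A_0$, where $A_0$ depends only on $f$.

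Put $A=4A_0$. For small $t$,
\[
e^{tG_{n+1}}-e^{tG_n}\le t\,e^{tG_n}w_n\cdot(2g_1-2A_0g_2)\circ f^n .
\]
After composition with $f^{-n}$, the right side has nonpositive conditional integral on every plaque. So $\int e^{tG_n}d\mu\le1$ for all $n$. Hence, with $t$ independent of $L$,
\begin{equation}\label{e.ld}
\mu\{G_\infty\ge\Lambda\}\le e^{-t\Lambda}\qquad(\Lambda>0).
\end{equation}

\smallskip\noindent
\emph{Step 2: $G_\infty$ is often large for $\sigma$.}
The Maharam extension $(x,y)\mapsto(fx,y+\varphi(x))$ preserves $\hat\sigma=\sigma\times e^{-\beta y}dy$. By Lemma \ref{l.sigma} it has no wandering sets of positive measure, so $N_n\to\infty$ almost everywhere. The functions $\omega$ and $\omega_*(y)=\omega(y)e^{\theta|y|/4}$ are $\hat\sigma$-integrable, and $\int g\omega\,d\hat\sigma>0$. By Hopf's theorem, the ratios
\[
\frac1{N_n}\sum_{k<n}\omega(y_k)\,g\circ f^k\qquad\text{and}\qquad\frac1{N_n}\sum_{k<n}\omega_*(y_k)
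\]
have finite limits almost everywhere, and the first limit is positive on a set of positive measure. Summation by parts shows that $G_\infty/L$ tends to this first limit as $L\to\infty$.

We can therefore fix $y$, a set $E$ with $\sigma(E)>0$, and constants such that on $E$ we have $N_n\to\infty$ and
\[
G_\infty\ge cL\ \ \text{for all }L\ge L_0,\qquad\sum_{k<n}\omega_*(y_k)\le CN_n\ \ \text{for all }n.
\]
Let $x\in E$. Over the indices with $L^2\le N_k\le2L^2$, the sum of $\omega(y_k)$ is at least $L^2-2$, and the sum of $\omega_*(y_k)$ is at most $CL^2$. So one of these indices, $n=n(x)$, has $|y_n|\le C$. Since $e^{\theta y}\le\omega_*(y)+\omega_*(y)^4$, we obtain
\begin{equation}\label{e.nx}
L^2\le N_n(x)\le2L^2,\qquad|S_n(x)|\le C,\qquad Z_n(x)\le CL^8 .
\end{equation}

\smallskip\noindent
\emph{Step 3: comparison.}
Let $r=L^{-10/\theta}$. For large $L$, the tubes $T(x,n(x),3r)$ with $x\in E$ are admissible. On $T(x,n,r)$, for $k\le n$, the functions $S_k$ and $g\circ f^k$ vary by $O(L^{-2})$. So $N_k$ varies by $O(1)$, and $\log w_k$ varies by $O(1/L)$. Together with \eqref{e.tail}, this gives $G_\infty\ge cL-C$ on the whole tube.

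By the Jacobian formula for $\sigma$, its $s$-regularity, Lemma \ref{l.tube}, \eqref{e.vol} and \eqref{e.nx},
\[
\sigma(T(x,n,3r))\le C\sigma(f^nT(x,n,3r))\le Cr^{d_s}J^s_n(x),\qquad\mu(T(x,n,r))\ge cr^dJ_n^s(x).
\]
Choose a maximal disjoint family of the tubes $T(x,n(x),r)$, taking them in order of increasing $n(x)$. By Lemma \ref{l.tube}(d), the corresponding tubes of radius $3r$ cover $E$. Using \eqref{e.ld},
\[
\sigma(E)\le Cr^{-d}\mu\{G_\infty\ge cL-C\}\le CL^{10d/\theta}e^{-tcL}.
\]
Letting $L\to\infty$ gives $\sigma(E)=0$, a contradiction.
\end{proof}

\subsection{End of the proof of Proposition \ref{p.div}}
Put $b(x,r)=\sigma(B(x,r))/r^d$. Suppose that $T=T(x,n,C_1r)$ is admissible, and let $r_n=re^{S_n(x)}$. Lemma \ref{l.tube} and \eqref{e.reg}, applied first to unstable and then to stable plaques, give
\[
\sigma(B(x,r))\le C\,\frac{r^{d_u}J^u_n(x)}{r_n^{d_u}}\,\sigma(T),\qquad
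\sigma(f^nT)\le C\,\frac{r^{d_s}J^s_n(x)}{r_n^{d_s}}\,\sigma(B(f^nx,2C_1r_n)).
\]
Also $e^{\beta S_n(x)}\sigma(T)\le C\sigma(f^nT)$. Combining these with \eqref{e.vol}, we get
\begin{equation}\label{e.transport}
e^{\beta S_n(x)}\,b(x,r)\le C\,b(f^nx,2C_1r_n).
\end{equation}
The same inequality holds for $f^{-1}$.

Let $\eps_1$ be small, $x'\in\cW^s_{\eps_1}(x)$ and $r\le\eps_1$. By \eqref{e.dom}, there is a first $n\ge0$ with $\dist(f^nx,f^nx')\le r_n$. For $k<n$ we have $r_k<100^{-k}\eps_1$, so $r^\theta Z_n(x)\le C\eps_1^\theta$. Moreover $S_k(x)-S_k(x')$ is bounded. If $\eps_1$ is small enough, we can apply \eqref{e.transport} forward from $x$, enlarge the resulting ball to one centered at $f^nx'$, and apply \eqref{e.transport} backward to $x'$. The factors $e^{\pm\beta S_n}$ cancel, and we obtain
\[
b(x,r)\le C\,b(x',Cr).
\]
The same holds for $x'\in\cW^u_{\eps_1}(x)$. By (R3) it then holds, with a larger $C$, for all $x,x'\in M$ and all small $r$.

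The integral $\int b(x,r)\,d\mu(x)$ is bounded above and below, so $c\le b(x,r)\le C$ for all $x$ and all small $r$. Given $x$ and $n\in\ZZ$, inequality \eqref{e.transport} with small enough $r$ now yields $e^{\beta S_n(x)}\le C$. The center is neutral. \qed

\section{Case I -- Repeated coupling}\label{s.renew}

In this section we prove Proposition \ref{p.renew}. Fix $\eta>0$.

\subsection{Couplings of infinite expected length}
Under $\PP_\mu$, reversibility shows that, given $z_{k+1},\dots,z_n$, the point $fz_k$ has density $q(z_{k+1},\cdot)$. So the conditional expectation of $1/q(fz_k,z_{k+1})$ is bounded. By \eqref{e.ZY}, $\EE(Y_n\mid z_n)\le CZ_n(x_n)$. Since $x_n$ has law $\mu$, Markov's inequality and \eqref{e.div} give $K_1$ with
\[
\sum_n\PP_\mu\{Y_n\le K_1\}=\infty .
\]

By Lemma \ref{l.lock}(b),(c), for each $K$ and all $z,z'$ that are close enough in terms of $K$,
\begin{equation}\label{e.harnack}
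\PP_{z'}\{Y_n\le C_2K\}\ge\tfrac12\,\PP_z\{Y_n\le K\}\qquad\text{for all }n.
\end{equation}
The function $z\mapsto\sum_n\PP_z\{Y_n\le K_1\}$ is unbounded. By compactness, it is unbounded on every neighborhood of some point $z_*$. By \eqref{e.harnack}, the numbers $p_n=\frac14\PP_{z_*}\{Y_n\le C_2K_1\}$ satisfy $\sum p_n=\infty$.

Let $U$ be a small ball around $z_*$, and let $z,z'\in U$. Take the coupling of Lemma \ref{l.lock}, and let $\tau'$ be the minimum of $\tau$ and the first $k$ with $Y_k>C_2^2K_1$. If $U$ is small enough, that lemma and \eqref{e.harnack} give
\[
\PP\{\tau'>n\}\ge p_n,\qquad\dist(z_k,z'_k)\le\eta\ \text{ for }k<\tau'.
\]
We call the time interval $[0,\tau')$ a \emph{lock}.

\subsection{Reaching $U$}
The union of the unstable leaves that meet $U$ is open, so by (R2) it has full measure. Under $\PP_z$, the support of $z_N$ contains $f^{N-1}\cW^u_{\eps/2}(fz)$. This set contains an unstable ball around $f^Nz$ whose radius tends to infinity with $N$. Since $\mu$ is invariant, $\mu\{z:\PP_z(z_N\in U)>0\}\to1$. Fix $N$ and $p>0$ such that the set
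\[
B=\{z:\ \PP_z(z_N\in U)\ge p\}
\]
has measure greater than $1-\eta$.

\subsection{End of the proof of Proposition \ref{p.renew}}
Start two chains at independent points with law $\mu$. Whenever they are not in a lock and both lie in $U$, start a lock. At all other times outside locks, move them independently. This is a Markovian coupling, and each chain is stationary.

Let $\ell_n$ be the number of locks that start before time $n$. If we truncate their lengths at $L$, their total length is at most $n+L$. Each truncated length has conditional expectation at least $\sum_{j<L}p_j$. Therefore
\[
\EE\,\ell_n\le\frac{n+L}{\sum_{j<L}p_j}\qquad\text{for every }L,
\]
and so $\EE\,\ell_n=o(n)$.

Suppose that time $k$ is outside the locks and both chains are in $B$. Then a lock starts within $N$ steps with conditional probability at least $p^2$. So the expected number of such times $k<n$ is at most $(N+1)p^{-2}\,\EE\,\ell_{n+N}=o(n)$. The expected number of times $k<n$ at which some chain is outside $B$ is at most $2\eta n$. During locks the distance is at most $\eta$. Hence $\limsup_n\iint W_n\,d\mu\,d\mu\le3\eta$. Since $\eta$ is arbitrary, Lemma \ref{l.vwb} applies. \qed

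\section{Case II -- Neutral center}\label{s.neutral}

In this section $f$ is $C^2$ with neutral center, and we prove Proposition \ref{p.neutral}.

\subsection{The center flow}
The bounded function $v=-\limsup_nS_n$ solves $\varphi=v\circ f-v$. By (R3) there is a H\"older solution, and so $E^c$ has an invariant H\"older norm. Let $\alpha$ be the 1-form with kernel $E^s\oplus E^u$ whose absolute value on $E^c$ is this norm. After decreasing $\theta$, it is $\theta$-H\"older. Let $\psi_t$ be the unit speed flow along the center foliation given by (R4). Both $\alpha$ and $\psi_t$ depend on a choice of sign, which we make locally and transport along orbits. With this convention, $f$ commutes with $\psi_t$.

Two center arcs related by stable holonomy have forward iterates of bounded length that converge to each other. So they have the same $\alpha$-length. Thus $\psi_t$ sends stable leaves to stable leaves, and likewise unstable leaves to unstable leaves. It need not preserve $\mu$.

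\begin{lemma}\label{l.cont}
For $m\le n$ and small $t$,
\[
W_{m,n}(z,z')\le Cn\dist(z,z')^{\theta^2},\qquad W_{m,n}(z,\psi_tz)\le C\sqrt n\,|t|\log(1/|t|).
\]
\end{lemma}

\begin{proof}
The numbers $s_k$ are bounded, so $\EE_zY_{2n}\le Cn$. The first estimate then follows from Lemma \ref{l.lock}.

For the second, associate to a path $(z_k)$ from $z$ a path $(z_k')$ from $\psi_tz$ by $z'_{k+1}=\pi z_{k+1}$. Here $\pi$ is the projection from $\cW^u_{10\eps}(fz_k)$ to the plaque of $fz_k'$. By induction, $z'_k$ is in the plaque of $\psi_tz_k$, and $\pi w$ lies on the unstable leaf of $\psi_tw$ at distance $O(|t|)$. So the backward orbits of $w$ and $\pi w$ stay $O(|t|)$-close.

The action of $Df$ on planes near $E^u$ is a contraction. It is Lipschitz in the base point because $f$ is $C^2$. So the unstable spaces along these two backward orbits are $O(|t|)$-close, and so are the values of $J_1^u$. Hence $\log\operatorname{Jac}\pi=O(|t|)$ and
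\[
|\log\rho(\pi p,\pi w)-\log\rho(p,w)|\le C\sum_{j\ge1}\min\{|t|,100^{-\theta j}\}\le\eta:=C|t|\log(1/|t|).
\]

Let $\PP'$ be the law on paths $(z_k)$ whose transition densities are the densities $q'$ of Lemma \ref{l.kernel}. Under $\PP'$, the associated path has law $\PP_{\psi_tz}$. That lemma gives $\int\sqrt{qq'}\ge1-C\eta^2$ at each step. So the Hellinger affinity of $\PP_z$ and $\PP'$ up to time $2n$ is at least $(1-C\eta^2)^{2n}$, and their total variation distance is at most $C\sqrt n\,\eta$. Since $\dist(z_k,z'_k)=O(|t|)$, the estimate follows.
\end{proof}

\subsection{An almost invariant pseudometric}

\begin{lemma}\label{l.D}
There are $\eps'>0$ and $C_3$ such that, for every large $n$, there are $k$ and $m\le n/\log n$ for which the functions
\[
D(x,y)=W_{m,n}(f^kx,f^ky),\qquad e(x)=\int_{\cW^u_{\eps'}(x)}D(x,y)\,dy
\]
have the following properties.
\begin{itemize}
\item[(a)] $D(x,y)\le1/n$ if $x$ and $y$ lie in a stable plaque.
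\item[(b)] $D(x,\psi_tx)\le C\sqrt n\,|t|\log(1/|t|)$ for small $t$.
\item[(c)] $D(x,y)\le C(e(x)+e(y))$ if $y\in\cW^u_{\eps'/2}(x)$.
\item[(d)] $D(x,y)\le1/n$ and $|e(x)-e(y)|\le1/n$ if $\dist(x,y)\le n^{-C_3}$.
\item[(e)] $\int e^2\,d\mu\le C(\log n)^3/n$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $k=\lceil4\theta^{-2}\log n\rceil$. For any $m\le n$, items (a), (b) and (d) follow from Lemma \ref{l.cont}. For (d) we also use that the Lipschitz constant of $f^k$ is at most a power of $n$, and that unstable plaques vary H\"older continuously in the $C^1$ topology. Item (c) is the triangle inequality, integrated over $\cW^u_{\eps'/2}(x)$.

We choose $m$ so that (e) holds. Let $\zeta$ be a partition of $M$ into at most $n^C$ sets of diameter at most $n^{-4/\theta^2}$. Let $i_m$ be the mutual information of $z_0$ and $\zeta(z_m)$ under $\PP_\mu$. Then $0\le i_m\le C\log n$, so some $m\le n/\log n$ satisfies
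\[
i_m-i_{m+k}\le C(\log n)^3/n .
\]
By stationarity and the Markov property, the left side is the mean relative entropy of the law of $\zeta(z_{m+k})$ given $z_k$ with respect to its law given $z_0$.

By Lemma \ref{l.cont}, $W_{m,n}(z,z')$ is at most $Cn^{-3}$ plus the total variation distance between the laws of $\zeta(z_m)$ under $\PP_z$ and $\PP_{z'}$. Run two conditionally independent chains from a common point $z_0$ with law $\mu$. Pinsker's inequality gives
\[
\EE\,D(x_k,x_k')^2=\EE\,W_{m,n}(z_k,z'_k)^2\le C(\log n)^3/n .
\]

Given $z_0$, the law of $fx_1=z_1$ dominates $c\rho(fz_0,w)\,dw$ on $\cW^u_\eps(fz_0)$. The steps from $fx_j$ to $fx_{j+1}$ preserve this leaf measure, and for $j\ge1$ they move points by at most $\eps/10$ in total. So the law of $fx_k$ dominates the same measure on $\cW^u_{\eps/2}(fz_0)$. Thus $x_k$ and $x'_k$ have density at least $c$ on $\cW^u_{2\eps'}(z_0)$, for a fixed small $\eps'$. Integrating over $z_0$, the law of $(x_k,x'_k)$ dominates $c\,d\mu(x)\,dy$ on $\{y\in\cW^u_{\eps'}(x)\}$. This proves (e).
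\end{proof}

\subsection{Local coordinates}
Fix $o\in M$. For $u\in\cW^u_a(o)$, $s\in\cW^s_a(o)$ and $|t|<a$, with $a$ small, let $[u,s,t]$ be the point where the unstable plaque of $\psi_ts$ meets the local center stable leaf of $u$. These are coordinates near $o$, in which the center flow translates the last variable. There is a continuous function $\Delta$, with $\Delta(o,s)=\Delta(u,o)=0$, such that
\begin{equation}\label{e.Delta}
[u,s,t]\ \text{ lies in the stable plaque of }\ \psi_{t+\Delta(u,s)}u .
\end{equation}

Suppose that for every $o$ the function $\Delta$ vanished near $(o,o)$. Then the level sets of $t$ would be the plaques of a codimension one topological foliation with leaves saturated by $\cW^s$ and $\cW^u$. This contradicts accessibility. So we fix $o$ such that $\Delta$ takes nonzero values arbitrarily near $(o,o)$.

Let $\nu=du\,ds\,dt$. It may be singular with respect to $\mu$, but the two measures are almost comparable at each scale. We write $B^r$ for the $r$-neighborhood of a set $B$.

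\begin{lemma}\label{l.compare}
Let $\kappa>0$. If $a$ is small enough, then for all small $r$ and all Borel sets $B$ in the coordinate box of size $a/2$,
\[
\nu(B)\le Cr^{-\kappa}\mu(B^r),\qquad\mu(B)\le Cr^{-\kappa}\nu(B^r).
\]
\end{lemma}

\begin{proof}
Unstable holonomy has bounded Jacobian. On the center stable leaf of $o$, the coordinate $t$ is a $C^1$ submersion with differential $\alpha$. So $\mu$ is comparable to the measure obtained by integrating leaf volume on unstable plaques over the stable plaque of $\psi_to$, and then over $t$.

For an integer $j$ consider the boxes, in coordinates,
\[
Q=f^{-j}\cW^u_\eps(f^ju)\times f^j\cW^s_\eps(f^{-j}s)\times(t-e^{-j},t+e^{-j}).
\]
Let $3Q$ be the box with all three radii tripled. By bounded distortion, $\nu(3Q)\le C\nu(Q)$. Since holonomies are H\"older, $3Q$ has diameter less than $r$ for $j=\lceil C\log(1/r)\rceil$, with $C$ independent of $a$.

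The map $u\mapsto[u,s,t]$ sends each point to one whose forward orbit stays $Ca$-close to its own. So the image of the first factor of $Q$ lies between two sets of the same kind, with radii $\eps/2$ and $2\eps$. Its volume therefore changes by a factor at most $Ce^{Ca^\theta j}$. The same holds for the second factor and the map $s\mapsto\psi_ts$, using backward orbits. Hence, for small $a$, the measures $\mu$ and $\nu$ agree on $Q$, and on $3Q$, up to a factor $Cr^{-\kappa}$. Now take a maximal disjoint family of boxes $Q$ centered in $B$. They lie in $B^r$, and the boxes $3Q$ cover $B$.
\end{proof}

We fix $\kappa$, small in terms of $f$ and $\theta$, and then $a$. We write $X\lesssim Y$ if $X\le C'n^{C\kappa}Y$ for all large $n$, where $C'$ is independent of $n$, and $C$ is independent of both $n$ and $\kappa$. Apply Lemma \ref{l.compare} to balls and to the superlevel sets of $e$, and use Lemma \ref{l.D}(d),(e). In the box of size $a/2$ this gives
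\begin{equation}\label{e.nu}
r^d\lesssim\nu(B(x,r))\lesssim r^d\quad(\text{small }r\ge1/n),\qquad\int e^2\,d\nu\lesssim1/n .
\end{equation}

From now on $u$ and $s$ range over fixed balls around $o$, of radius less than $a/2$, on which $|\Delta|\le a/100$. Put $E(u,s)=1/n+\int_{-a/2}^{a/2}e([u,s,t])\,dt$. By \eqref{e.nu} we can choose $(u_0,s_0)$, depending on $n$, with
\begin{equation}\label{e.base}
E(u_0,s_0)^2+\int E(u_0,s)^2\,ds+\int E(u,s_0)^2\,du\lesssim1/n .
\end{equation}
Define
\begin{gather*}
\Delta_0(u,s)=\Delta(u,s)-\Delta(u_0,s)-\Delta(u,s_0)+\Delta(u_0,s_0),\\
F_l(t)=\int_{-l}^{l}D(\psi_{t'}u_0,\psi_{t'+t}u_0)\,dt',\qquad h(u,s)=F_{a/4}(\Delta_0(u,s)).
\end{gather*}
By \eqref{e.Delta}, the point $\psi_{t'}u_0$ is joined to $\psi_{t'+\Delta_0(u,s)}u_0$ by a path with three stable and two unstable arcs. It passes through $[u_0,s,t_1]$, $[u,s,t_1]$, $[u,s_0,t_2]$ and $[u_0,s_0,t_2]$, where $t_1=t'-\Delta(u_0,s)$ and $t_2=t_1+\Delta(u,s)-\Delta(u,s_0)$. By Lemma \ref{l.D}(a),(c), $h(u,s)$ is at most $C$ times the sum of the four corresponding values of $E$. Hence
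\begin{equation}\label{e.h}
\iint h^2\,du\,ds\lesssim1/n .
\end{equation}

We will also use the following subadditivity:
\begin{equation}\label{e.subadd}
t=\sum_i\pm\Delta_0(u_i,s_i),\quad|t|\le a/25\qquad\Longrightarrow\qquad F_{a/10}(t)\le\sum_ih(u_i,s_i).
\end{equation}
Indeed, each term has size at most $a/25$, so the terms can be ordered with all partial sums in $[-a/25,a/25]$. The triangle inequality for $D$ then gives \eqref{e.subadd}.

\subsection{Sweeping out a disk}
The next goal is to approximate every small $t$ by a sum as in \eqref{e.subadd} with small right side.

\begin{lemma}\label{l.sweep}
Consider a square grid of $R\times R$ cells, $R\ge2$, with weights $w\ge0$ on the edges and an antisymmetric function $\Phi$ on the oriented edges. For a set of cells $P$, let $\Phi(P)$ be the sum of $\Phi$ over its oriented boundary $\partial P$. Let $P_0$ be the whole grid, and suppose that $|\Phi|\le\delta$ on each single cell. Then for every $t$ between $0$ and $\Phi(P_0)$ there is $P$ with
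\[
|\Phi(P)-t|\le\delta,\qquad\sum_{\partial P}w\le\sum_{\partial P_0}w+C\log R\,\Big(\sum w^2\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
A rectangle whose longer side is $l\ge2$ has at least $l/4$ disjoint straight cuts through the middle third of that side. Each cut has at most $l$ edges. By Cauchy--Schwarz, one of them has weight at most $2(\sum w^2)^{1/2}$.

We maintain a set $P$ and a rectangle $Q$ disjoint from it, such that $t$ lies between $\Phi(P)$ and $\Phi(P\cup Q)$. Start with $P=\emptyset$ and $Q=P_0$. Cut $Q$ as above into $Q_1$ and $Q_2$. One of the pairs $(P,Q_1)$ and $(P\cup Q_1,Q_2)$ has the same property. After $O(\log R)$ steps, $Q$ is a single cell. At that point $\partial P$ lies in the union of $\partial P_0$ and the cuts that were used.
\end{proof}

\begin{lemma}\label{l.shift}
There is $t_0>0$, independent of $n$, such that $F_{a/20}(t)\lesssim n^{-\theta/(4+2\theta)}$ uniformly for $|t|\le t_0$.
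\end{lemma}

\begin{proof}
Choose $(u,s)$ very near $(o,o)$ with $\Delta(u,s)\ne0$. Consider the loop through $o$, $s$, $[u,s,0]$, $\psi_{\Delta(u,s)}u$ and $u$. It consists of stable and unstable arcs and one center arc, so the integral of $\alpha$ over it is nonzero. In a smooth chart, fill the loop by a Lipschitz map $\Gamma$ from $[0,1]^2$ to a small ball around $o$. Fix $t_0\in(0,a/50)$ such that the integral of $\alpha$ over every small translate of the loop has absolute value at least $2t_0$.

\smallskip\noindent
\emph{A random grid.}
Let $R=\lceil n^{1/(2+\theta)}\rceil$ and $r=1/R$. Choose a vector $v$ uniformly in a small fixed ball. Given $v$, choose independent points $p_i=[u_i,s_i,t_i]$, indexed by the vertices $i$ of the grid, where $p_i$ has the law of $\nu$ normalized on $B(\Gamma(i/R)+v,r)$. Orient the edges. For an edge from $i$ to $j$ put
\[
\Phi(i,j)=\Delta_0(u_j,s_i)-\Delta_0(u_i,s_i),\qquad w(i,j)=h(u_j,s_i)+h(u_i,s_i),
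\]
and extend $\Phi$ antisymmetrically.

\smallskip\noindent
\emph{The weights.}
By \eqref{e.nu}, the pair $(p_i,p_j)$ has density $\lesssim r^{-d}$ with respect to $\nu\times\nu$, and $\dist(p_i,p_j)\le Cr$. Exchanging the coordinates $u_i$ and $u_j$ preserves $\nu\times\nu$. It moves each point along its unstable plaque to the center stable leaf of the other, hence by at most $Cr$. So \eqref{e.nu} and \eqref{e.h} give $\EE\,w(i,j)^2\lesssim1/n$. We fix a realization with
\[
\sum w^2\lesssim R^2/n,\qquad\sum_{\partial P_0}w\lesssim R/\sqrt n .
\]

\smallskip\noindent
\emph{The function $\Phi$.}
Join $p_i$ to $[u_j,s_i,t_i]$ by an unstable arc, and continue to $p_j$ by a stable arc and a center arc. This path has length $O(r)$. Put $G([u,s,t])=t+\Delta(u,s)-\Delta(u,s_0)$. By \eqref{e.Delta}, the integral of $\alpha$ over the path equals $G(p_j)-G(p_i)-\Phi(i,j)$. Since $\alpha$ is H\"older, its integral over any loop of length $O(r)$ is $O(r^{1+\theta})$. Replacing the path by the straight segment, we get
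\[
\Phi(i,j)=G(p_j)-G(p_i)-\int_{p_i}^{p_j}\alpha+O(r^{1+\theta}).
\]
Thus $\Phi=O(r^{1+\theta})$ on each cell. Moreover $-\Phi(P_0)$ is within $O(r^\theta)$ of the integral of $\alpha$ over the translated loop. So $|\Phi(P_0)|\ge t_0$ for large $n$.

\smallskip\noindent
\emph{Conclusion.}
Let $|t|\le t_0$ have the sign of $\Phi(P_0)$, and take $P$ from Lemma \ref{l.sweep}. Apply \eqref{e.subadd} to $\Phi(P)$, and Lemma \ref{l.D}(b) to $t-\Phi(P)$. This gives
\[
F_{a/10}(t)\lesssim\frac R{\sqrt n}+\frac{\sqrt n}{R^{1+\theta}}\lesssim n^{-\theta/(4+2\theta)}.
\]
The other sign follows from $F_{a/20}(-t)\le F_{a/10}(t)$.
\end{proof}

\subsection{End of the proof of Proposition \ref{p.neutral}}
By Lemma \ref{l.shift} and Fubini's theorem, there is a point $p_*$, depending on $n$, such that
\[
\int_{|t|\le t_0/2}D(p_*,\psi_tu_0)\,dt\lesssim n^{-\theta/(4+2\theta)} .
\]
Put $g_n=D(p_*,\cdot)$. There is a neighborhood $V'$ of $o$, independent of $n$, on which $|t+\Delta(u_0,s)|\le t_0/2$. For $x=[u,s,t]\in V'$, Lemma \ref{l.D} gives
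\[
D(x,\psi_{t+\Delta(u_0,s)}u_0)\le Ce(x)+Ce([u_0,s,t])+1/n .
\]
With \eqref{e.nu} and \eqref{e.base}, we get $\int_{V'}g_n\,d\nu\lesssim n^{-\theta/(4+2\theta)}$. By Lemmas \ref{l.compare} and \ref{l.D}(d), the same bound holds for $\int_Vg_n\,d\mu$, where $V$ is a smaller fixed neighborhood of $o$. Since $\kappa$ is small, this integral tends to zero.

We have $0\le g_n\le1$ and
\[
\int\!\!\int_{\cW^u_{\eps'}(x)}|g_n(x)-g_n(y)|\,dy\,d\mu(x)\le\int e\,d\mu\to0 .
\]
So every weak accumulation point of $(g_n)$ in $L^2(\mu)$ is essentially constant on almost every unstable leaf. By (R2) it is constant, and it vanishes on $V$. Therefore $\int g_n\,d\mu\to0$. Finally, by invariance of $\mu$,
\[
\iint W_n\,d\mu\,d\mu\le\frac mn+\iint D\,d\mu\,d\mu\le\frac1{\log n}+2\int g_n\,d\mu\to0 .
\]
By Lemma \ref{l.vwb}, $f$ is Bernoulli. \qed

\end{document}
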